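# No transition at √p: the minimax rate for one coefficient in sparse regression with unknown design covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** The debiased Lasso estimates one coefficient of an $s$-sparse regression with error $n^{-1/2}+s\log p/n$. With unknown design covariance, this rate was known to be optimal only for $s\le p^{1/2-c}$. For $p=\lceil\gamma n\rceil$ with $\gamma>1$, we determine the minimax rate at every sparsity, up to logarithmic factors. It is $n^{-1/2}+\min\{s/n,\sqrt{s^\theta/n}\}$, where $\theta\in(0,1)$ is a harmonic measure. It follows that root-$n$ inference is impossible whenever $p\ge(1+c)n$ and $s\gg\sqrt n$. It also follows that, when $p/n\to\infty$, the debiased Lasso has the optimal exponent on both sides of $s=\sqrt p$.

## 1. Problem and results

We observe $n$ independent pairs $(W_i,Y_i)$ with
$$Y_i=W_i^\top\beta+\sigma\xi_i,\qquad W_i\sim N(0,\Gamma)\text{ in }\mathbb R^p,$$
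where $\xi_i\sim N(0,1)$ is independent of $W_i$. Fix $\kappa>1$. The parameters are unknown and lie in
$$\Theta=\{(\beta,\Gamma,\sigma):\ \|\beta\|_0\le s,\ \|\beta\|_2\le1,\ \kappa^{-1}I\preceq\Gamma\preceq I,\ 0<\sigma\le1\}.$$

Let $\mathcal R(n,p,s)$ be the infimum of those $x$ for which some estimator satisfies $|\hat\beta_1-\beta_1|\le x$ with probability at least $0.95$ throughout $\Theta$. It is nondecreasing in $s$. It is also nondecreasing in $p$, since one can append irrelevant independent covariates.

For $\gamma>1$, put
$$r=1-1/\kappa,\qquad J=[0,r],\qquad D=\{\zeta\in\mathbb C:|\zeta|<\sqrt\gamma\}.$$
Let $h$ be harmonic on $D\setminus J$, with boundary values $1$ on $J$ and $0$ on $\partial D$. Define
$$\theta=\theta(\gamma,\kappa)=h(1)\in(0,1).$$
This is the probability that planar Brownian motion started at $1$ hits $J$ before leaving $D$. By recurrence, $\theta\to1$ as $\gamma\to\infty$.

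### Best previous results

**Upper bound.** The debiased Lasso [1–3] gives
$$\mathcal R\le C\,(n^{-1/2}+s\log p/n).\tag{1}$$
The versions in [3, 4] need no sparsity of $\Gamma^{-1}$.

**Sparse lower bound.** Cai and Guo [4] proved that (1) is sharp when $s\le c\min\{p^\nu,n/\log p\}$ for a fixed $\nu<1/2$; see also Javanmard and Montanari [5]. The restriction $\nu<1/2$ persists in later work, including Bradic, Fan and Zhu [6] and Xie and Huang [7].

**Dense case.** For $s=p$ and $p/n=\gamma>1$, Lu [8] recently proved that the minimax root mean squared error has order $n^{-(1-\theta)/2}$, and expressed $1-\theta$ by elliptic integrals. Monotonicity transfers this lower bound only to sparsities above $n$.

A polynomial gap therefore remained for $\sqrt p\ll s\ll n$. For $p\asymp n$ and $s\le n$, these results give no lower bound beyond $n^{-1/2}$. For example, they do not decide whether root-$n$ inference is possible for $p=2n$ and $s=n^{0.9}$, as it is when $\Gamma=I$ is known [5]. The threshold $\sqrt p$ could well have been real, since the rates for other sparse functionals do change there [9].

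### New results

**Theorem 1.** Fix $\gamma,\kappa>1$ and let $p=\lceil\gamma n\rceil$. There are $c,C>0$ such that, for all large $n$ and all $1\le s\le p$,
$$\mathcal R\ \ge\ c\left[\frac1{\sqrt n}+\min\left\{\frac{s}{n\log(2+s^2/n)},\ \frac{s^{\theta/2}}{\sqrt n\,\log^{10}n}\right\}\right],\tag{2}$$
$$\mathcal R\ \le\ C\left[\frac1{\sqrt n}+\min\left\{\frac{s\log n}{n},\ \frac{s^{\theta/2}\log^2n}{\sqrt n}\right\}\right].\tag{3}$$
The lower bound holds even when $\sigma=1$ is known.

Up to logarithmic factors, there are three phases.

| Sparsity | Minimax rate |
|---|---|
| $s\le\sqrt n$ | $n^{-1/2}$ |
| $\sqrt n\le s\le n^{1/(2-\theta)}$ | $s/n$ |
| $n^{1/(2-\theta)}\le s\le p$ | $\sqrt{s^\theta/n}$ |

**Corollary 2.** Fix $\kappa>1$.

(a) If $\liminf p/n>1$ and $s/\sqrt n\to\infty$, then $\sqrt n\,\mathcal R\to\infty$.

(b) For every $\eta\in(0,1)$ there are $\gamma_0,c,C>0$ such that, for all large $n$, all $p\ge\gamma_0n$ and all $s\le n^{1-\eta}$,
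$$c\Big(\frac1{\sqrt n}+\frac{s}{n\log n}\Big)\le\mathcal R\le C\Big(\frac1{\sqrt n}+\frac{s\log p}{n}\Big).$$

Part (b) removes the condition $s\le p^\nu$ from the Cai–Guo theorem, at the cost of two logarithms. Theorem 1 shows that some hypothesis like those in (b) is necessary, because (1) is polynomially suboptimal in the third phase.

The main contribution is the lower bound (2). The last term of (3) comes from applying Lu's analytic filter, with a different degree, to Lasso residuals. Lu also discusses using that filter for debiasing. We give a self-contained proof.

### The idea

George and Canonne [10], building on [11], showed that the transition at square-root sparsity disappears in robust sparse testing. They tie an unconstrained nuisance, the contamination, to the hidden sparse vector. The nuisance then cancels the moment that a dense test would detect.

We use the same mechanism without contamination, taking the design covariance as the nuisance. Write $W=(A,X)$. A nonzero $\beta_1$ correlates the noises of $A$ and $Y$. We cancel this correlation by tying the regression of $A$ on $X$ to the sparse coefficients of $Y$. Exact cancellation would require the nuisance to depend on the pseudo-inverse of the realized design. We construct a prior on the covariance that imitates this dependence, and $\theta$ measures the cost of the imitation.

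## 2. Three lemmas

Write $\ell=\log n$ and $d=p-1$. Constants depend only on $\gamma,\kappa$, and asymptotic statements are uniform in $s$. "With high probability" means with probability $1-o(1)$. Unmarked norms are Euclidean or operator norms.

We use a standard consequence of Pinsker's inequality. If $C_1,C_2\succeq I/4$, then
$$\mathrm{TV}\big(N(m_1,C_1),N(m_2,C_2)\big)\le C\big(\|m_1-m_2\|+\|C_1-C_2\|_F\big).\tag{4}$$
We write $d_H(f,g)=\|\sqrt f-\sqrt g\|_2$ for Hellinger distance. It dominates total variation, and its square is subadditive over products.

### 2.1 Sparse laws that imitate a shift or a change of variance

Constructions of this kind appear in work on estimating a null distribution [12, 13]. We need a version with a continuous parameter.

**Lemma 3.** Let $k\ge2$ be an integer and $0<\varepsilon\le1$. There are laws $\pi_u$, for $|u|\le\varepsilon/(20\sqrt k)$, and $\mu_u$, for $|u|\le\varepsilon/(200k)$, with the following properties. Each puts mass at least $1-\varepsilon$ at zero and has second moment at most $k\varepsilon$. Moreover,
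$$d_H\big(\pi_u*N(-u,1),\ \pi_0*N(0,1)\big)\le\varepsilon2^{-k},$$
$$d_H\big(\mu_u*N(0,1-u),\ \mu_0*N(0,1)\big)\le\varepsilon2^{-k}.$$

*Proof.* Let $a=\sqrt k/10$, $i\in\{1,2\}$ and $M_i=(k/a)^i$. For a polynomial $f$ of degree at most $k$, Bernstein's inequality applied to $f(a\sin t)$ gives $|f^{(i)}(0)|\le M_i\sup_{[-a,a]}|f|$. By the Hahn–Banach and Riesz theorems, there is a signed measure $m_i$ on $[-a,a]$, of total variation at most $M_i$, with
$$\int x^j\,dm_i=\mathbf 1\{j=i\}\qquad(0\le j\le k).$$

For $|u|\le u_i:=\varepsilon/(2M_i)$, let $Q_u$ be the compound Poisson law with jump measure $u_i|m_i|+um_i$. This measure is nonnegative and has mass at most $\varepsilon$. Hence $Q_u\{0\}\ge1-\varepsilon$, and $Q_u$ has second moment at most $a^2(\varepsilon+\varepsilon^2)\le k\varepsilon$. Since $m_i$ has total mass zero, $\partial_uQ_u=Q_u*m_i$.

For $i=1$, set $\pi_u=Q_u$ and let $g_u$ be the $N(-u,1)$ density. For $i=2$, set $\mu_u=Q_u$ and let $g_u$ be the $N(0,1-u)$ density. In both cases $\partial_ug_u=-(-1)^ig_u^{(i)}/i!$. Therefore $\partial_u(Q_u*g_u)=Q_u*e_u$, where
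$$e_u=m_i*g_u+\partial_ug_u=\sum_{j>k}\frac{(-1)^j}{j!}\,g_u^{(j)}\int x^j\,dm_i .$$
The variance of $g_u$ is at least $1/2$, so orthogonality of the Hermite polynomials gives
$$\int\frac{e_u^2}{g_u}\le M_i^2\sum_{j>k}\frac{(2a^2)^j}{j!}\le M_i^2\sum_{j>k}(e/50)^j\le M_i^24^{-k}.$$
By Cauchy–Schwarz, $(Q_u*e_u)^2/(Q_u*g_u)\le Q_u*(e_u^2/g_u)$. Thus $\|\partial_u\sqrt{Q_u*g_u}\|_2\le M_i2^{-k}/2$. Integrating in $u$ finishes the proof. ∎

### 2.2 Approximating $1/x$ with constrained poles

In the next two lemmas, $\sqrt n\le s\le n$. Define
$$J'=\Big[\frac r{2\ell},\,r-\frac r{2\ell}\Big],\qquad z(y)=\frac{(1-y)(\gamma-y)}y,$$
$$E=\{x\in\mathbb R:|x-1-\gamma|\le2\sqrt\gamma+\ell^{-2}\}.$$
The interval $E$ is a slight enlargement of the Marchenko–Pastur bulk. For large $n$ it is bounded away from zero. Also $z(y)\ge z(r)>0$ on $J'$.

**Lemma 4.** There are $K=O(\ell)$ points $y_j\in J'$ and real numbers $a_j$ such that, with $z_j=z(y_j)$ and $q(x)=\sum_{j\le K}a_j/(x+z_j)$,
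$$\sup_{x\in E}|1-xq(x)|\le Cs^{-\theta/2},\qquad \max_j|a_j|\le C\ell\,s^{(1-\theta)/2}.$$

*Proof.* Let $\varphi_y(\zeta)=\sqrt\gamma(\zeta-y)/(\gamma-y\zeta)$. It has modulus one on $\partial D$, and $\varphi_y(\gamma/\zeta)=1/\varphi_y(\zeta)$. For $y,y'\in J$, the quantity $|\varphi_y(y')|$ is symmetric in $y,y'$ and at most a constant $c_*<1$.

Put $\lambda=s^{-1/2}$. Maximize
$$\lambda^{-K}\prod_{i<j\le K}|\varphi_{y_i}(y_j)|$$
over $K\ge0$ and $y_1,\dots,y_K\in J'$. The expression tends uniformly to zero as $K\to\infty$, so a maximizer exists. It has $K\ge1$ distinct points. Let $B=\prod_j\varphi_{y_j}$. Comparing with the configurations obtained by adding or deleting one point gives
$$\sup_{J'}|B|\le\lambda,\qquad \prod_{i\ne j}|\varphi_{y_i}(y_j)|\ge\lambda\quad\text{for each }j.\tag{5}$$
The second inequality implies $c_*^{K-1}\ge\lambda$, so $K=O(\ell)$. It also implies $|B'(y_j)|\ge c\lambda$.

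Let $\tilde h$ be defined like $h$, with $J'$ in place of $J$. The contraction $\Phi(\zeta)=r/2+(1-1/\ell)(\zeta-r/2)$ maps $J$ onto $J'$ and $D$ into itself. By the maximum principle,
$$\tilde h(1)\ge h(\Phi^{-1}(1))=\theta-O(1/\ell).$$
Since $\log|B|$ is subharmonic, the first inequality in (5) now gives
$$0<B(1)\le\lambda^{\tilde h(1)}\le Cs^{-\theta/2}.$$

Set $x(\zeta)=1+\gamma-\zeta-\gamma/\zeta$, so that $x(1)=0$ and $x(y_j)=-z_j$. The function $B+1/B$ is invariant under $\zeta\mapsto\gamma/\zeta$. Hence
$$F(x(\zeta))=\frac{B(\zeta)+1/B(\zeta)}{B(1)+1/B(1)}$$
defines a real rational function $F$. It satisfies $F(0)=1$, is finite at infinity, and its only poles are simple poles at the $-z_j$. So $q(x)=(1-F(x))/x$ has the required form. Its residues satisfy
$$|a_j|\le\frac{B(1)\,|x'(y_j)|}{z_j|B'(y_j)|}\le\frac{CB(1)}{y_j\lambda}\le C\ell s^{(1-\theta)/2}.$$

Finally, each point of $E$ equals $x(\zeta)$ for some $\zeta$ with $|\zeta|=\sqrt\gamma\,(1+O(1/\ell))$. At such a point, each of the $O(\ell)$ factors of $B$ has modulus $1+O(1/\ell)$. Thus $|F|\le CB(1)$ on $E$. ∎

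### 2.3 A covariance prior with a Gaussian posterior

Let $N=\lfloor n/\ell^6\rfloor$. Let $V$ be a matrix with $d$ rows whose columns form $K$ groups. Group $j$ consists of a block $V_j\in\mathbb R^{d\times N}$ and one further column $v_j$. The total number of columns is $m=K(N+1)=O(n/\ell^5)$.

Give $V$ the density proportional to
$$\det(I+VV^\top)^{-n/2}\exp\Big(-\frac n2\sum_jz_j\big(\|V_j\|_F^2+\|v_j\|^2\big)\Big).\tag{6}$$
Given $V$, let $X\in\mathbb R^{n\times d}$ have independent $N(0,\Sigma)$ rows, where $\Sigma=(I+VV^\top)^{-1}$. Write
$$H=X/\sqrt n,\qquad S=H^\top H,\qquad G_j=(S+z_jI)^{-1}.$$
Note that $\|G_j\|\le C$. Call $X$ *good* if the spectrum of $HH^\top$ lies in $E$.

**Lemma 5.** Given $X$, the columns of $V$ are independent, and those in group $j$ have law $N(0,G_j/n)$. With high probability, $X$ is good and $\|V\|^2\le\kappa-1-c/\ell$.

*Proof.* As a function of $V$, the likelihood of $X$ is proportional to
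$$\det(I+VV^\top)^{n/2}\exp\big(-\tfrac n2\operatorname{tr}V^\top SV\big).$$
Multiplying by (6) cancels the determinant and proves the first claim.

For every $V$, we have $\Sigma\preceq I$, and at least $d-m$ eigenvalues of $\Sigma$ equal one. Diagonalizing $\Sigma$ gives
$$Z_0Z_0^\top/n\preceq HH^\top\preceq ZZ^\top/n,\qquad \operatorname{rank}(ZZ^\top/n-HH^\top)\le m,$$
where $Z$ is a standard Gaussian $n\times d$ matrix and $Z_0$ consists of $d-m$ of its columns. For $d'\ge n$, the singular values of a standard Gaussian $n\times d'$ matrix lie within $\sqrt n+\ell$ of $\sqrt{d'}$ with high probability [14]. So $X$ is good with high probability.

The empirical spectral distribution of $ZZ^\top/n$ is within Kolmogorov distance $O_P(n^{-1/2})$ of the corresponding Marchenko–Pastur law [15]. A perturbation of rank $m$ changes it by at most $m/n$. Therefore, uniformly in $j$,
$$n^{-1}\operatorname{tr}G_j=M(z_j)+O_P(\ell^{-5}),$$
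where $M(z)$ is the unique positive root of the Marchenko–Pastur equation $z=\gamma/M-1/(1+M)$. Substitution shows that $M(z(y))=y/(1-y)$. Since $r/(1-r)=\kappa-1$ and $y_j\in J'$, with high probability
$$M_*:=\max_j n^{-1}\operatorname{tr}G_j\le\kappa-1-c/\ell.$$

Given $X$ and a unit vector $x\in\mathbb R^m$, the vector $Vx$ is centered Gaussian. Its covariance has trace at most $M_*$ and norm at most $C/n$. Gaussian concentration gives
$$P\big(\|Vx\|>\sqrt{M_*}+\ell^{-2}\mid X\big)\le e^{-cn/\ell^4}.$$
The unit sphere has an $\ell^{-2}$-net of size at most $(3\ell^2)^m=e^{o(n/\ell^4)}$. A union bound gives $\|V\|\le\sqrt{M_*}+O(\ell^{-2})$ with high probability. ∎

## 3. Proof of the lower bound

The bound $\mathcal R\ge c/\sqrt n$ follows by comparing $\beta=\pm cn^{-1/2}e_1$ with $\Gamma=I$ and $\sigma=1$. This proves (2) for $s\le\sqrt n$.

Now assume $\sqrt n\le s\le n/\ell^2$. Larger $s$ is treated at the end.

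### 3.1 Two priors

By Lemma 4, $\|H\|$ and $\|Hq(S)\|=\|q(HH^\top)H\|$ are bounded for good $X$. Choose a constant $0<c_0\le1/4$ such that both norms are at most $1/(4c_0)$ for good $X$. Set
$$\varepsilon=\frac s{100p},\qquad k=\lceil\log_2(4+s^2/n)\rceil,\qquad \rho=\frac{\varepsilon}{200k},$$
$$t=\min\{1,\ \sqrt n\,s^{\theta/2-1}\ell^{-8}\},\qquad \tau=2c_0^2\rho t,\qquad L=\ell^{-3}.$$
Applying either comparison of Lemma 3 to $d$ independent coordinates costs at most
$$\sqrt d\,\varepsilon2^{-k}\le1/400\tag{7}$$
in total variation.

For each sign $\omega\in\{-1,1\}$, draw the parameters as follows.

1. Draw $V$ from (6). Independently draw $U\sim\mu_{-\omega\rho}^{\otimes d}$ and $U'\sim\mu_{\omega\rho}^{\otimes d}$. Put
$$g=c_0(U-U'),\qquad b=c_0(U+U'),\qquad T=\operatorname{supp}g.$$

2. Define
$$w_j=\frac{ta_j\sqrt n}{N}V_j^\top g,\qquad \alpha=\sum_{j\le K}\Big(V_jw_j+\sqrt{(L^2-\|w_j\|^2)_+}\;v_j\Big).$$

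3. Write $\alpha_T$ for $\alpha$ with its coordinates outside $T$ set to zero, and similarly $\alpha_{T^c}$. Let $\delta$ be the vector $-\omega\tau\sqrt n\,\alpha_{T^c}/c_0$, with each coordinate clipped to $[-\rho,\rho]$. Draw $U''\sim\bigotimes_i\pi_{\delta_i}$. This is allowed because $\rho\le\varepsilon/(20\sqrt k)$.

4. Set
$$\beta_1=\omega\tau,\qquad \beta_{-1}=\frac{b+c_0U''}{\sqrt n}-\omega\tau\alpha_T.$$

Given these parameters, draw $X$ with independent $N(0,\Sigma)$ rows, and draw independent $\xi,\xi'\sim N(0,I_n)$. The design matrix is $(A,X)$ and the response is $Y$, where
$$A=X\alpha+\xi',\qquad Y=\beta_1A+X\beta_{-1}+\xi.$$
This is a Gaussian regression model with independent rows and $\sigma=1$. Let $P_\omega$ be the marginal law of $(X,A,Y)$.

### 3.2 The parameters are admissible

Each of $U,U',U''$ has support size stochastically dominated by $\mathrm{Bin}(d,\varepsilon)$, and each has norm $O_P(\sqrt{s\ell})$. The support of $\beta_{-1}$ lies in the union of their supports. Hence $\|\beta\|_0\le s$ with high probability.

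Lemma 4 and the choice of $t$ give
$$\Lambda:=\frac{t\max_j|a_j|\,\|g\|}{\sqrt N}=O_P(\ell^{-7/2}).\tag{8}$$
For $g\ne0$, put
$$\chi_j=\frac{n\|V_j^\top g\|^2}{N\,g^\top G_jg}.$$
For $g=0$, put $\chi_j=1$. By Lemma 5, given $X$ and $g\neq0$, the variable $N\chi_j$ is chi-squared with $N$ degrees of freedom. Thus $\max_j\chi_j\le2$ with high probability, and
$$\mathbb E\sum_j|\chi_j-1|\le K\sqrt{2/N}.\tag{9}$$
Now $\|w_j\|^2=t^2a_j^2\chi_j\,g^\top G_jg/N\le C\chi_j\Lambda^2$. So, with high probability,
$$\max_j\|w_j\|\le L\qquad\text{and}\qquad\|\alpha\|\le\|V\|\sqrt K\,L\le\ell^{-2}.\tag{10}$$
In particular, $\|\beta\|=O_P(\sqrt{s\ell/n}+\tau)=o_P(1)$.

By (10) and Lemma 5, with high probability the covariance of a row of $(A,X)$ has spectrum in
$$\Big[\frac{(1-\ell^{-2})^2}{\kappa-c/\ell},\ (1+\ell^{-2})^2\Big].$$
Divide all covariates by $1+\ell^{-2}$ and multiply $\beta$ by the same number. The resulting parameters lie in $\Theta$ with high probability. This deterministic rescaling preserves total variation and increases $|\beta_1|$, so we may ignore it below.

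Finally, clipping is unlikely. The density (6) is invariant under $V\mapsto OV$ for orthogonal $O$. If $Og=g$, this map fixes every $w_j$ and sends $\alpha$ to $O\alpha$. So, given $g$, the vector $\alpha_{T^c}$ is spherically symmetric in $\mathbb R^{T^c}$. Since $|T^c|\ge d/2$ with high probability, (10) yields
$$\sqrt n\,\|\alpha_{T^c}\|_\infty=O_P(\ell^{-2}\sqrt\ell)=o_P(1).$$
As $\tau/c_0\le\rho$, with high probability no coordinate of $\delta$ is clipped. In that case
$$Y=Hb+c_0H(U''-\delta)+\omega\tau\xi'+\xi.\tag{11}$$

### 3.3 The two laws are close

We prove that
$$\mathrm{TV}(P_1,P_{-1})\le6/400+o(1).\tag{12}$$
The law of $X$ does not depend on $\omega$. At a cost of $o(1)$, we restrict attention to good $X$ and take (11) as the definition of $Y$.

**Step 1: remove the shift.** Condition on $(V,X,U,U',\xi')$, which fixes $A$ and $\delta$. Since $c_0\|H\|\le1/4$, we may write $\xi=c_0H\nu_0+\xi_0$, with independent $\nu_0\sim N(0,I_d)$ and $\xi_0\sim N(0,I-c_0^2HH^\top)$.

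Then $Y$ depends on $U''$ only through $U''-\delta+\nu_0$. By Lemma 3 and (7), we may replace $U''-\delta$ with a vector $U^0\sim\pi_0^{\otimes d}$ that is independent of everything else. This costs at most $1/400$ for each sign. We now have
$$Y=Hb+c_0HU^0+\omega\tau\xi'+\xi.$$

**Step 2: integrate out the covariance.** Condition instead on $X,U,U',U^0$ and all the vectors $V_j^\top g$. These determine the $w_j$ and the $\chi_j$. Put
$$\Pi_j=\frac{G_jgg^\top G_j}{g^\top G_jg},$$
with $\Pi_j=0$ if $g=0$. Then $\|\Pi_j\|_F\le\|G_j\|\le C$.

By Lemma 5 and Gaussian conditioning, the columns of $V$ remain independent Gaussian vectors. For $g\neq0$, a column $v$ of $V_j$ has conditional mean $G_jg\,(g^\top v)/(g^\top G_jg)$ and conditional covariance $(G_j-\Pi_j)/n$. The column $v_j$ still has law $N(0,G_j/n)$. Therefore, on the event $\max_j\|w_j\|\le L$,
$$\sqrt n\,\alpha\sim N\Big(t\sum_ja_j\chi_jG_jg,\ \ L^2\sum_jG_j-\sum_j\|w_j\|^2\Pi_j\Big).$$
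This formula also holds for $g=0$.

Replace this conditional law with $N\big(tq(S)g,\ L^2\sum_jG_j\big)$. By (8) and (9), the mean changes by at most
$$C\Lambda\sqrt N\sum_j|\chi_j-1|=O_P(\ell^{-5/2}).$$
The covariance changes by at most $CKL^2=o(1)$ in Frobenius norm.

Recall that $A=H\sqrt n\,\alpha+\xi'$ and that $\|H\|\le C$. Both before and after the replacement, $(A,Y)$ is conditionally Gaussian. Its covariance is at least $I/4$, because of the independent noise $(\xi',\omega\tau\xi'+\xi)$. By (4), the conditional total variation is $o_P(1)$. It is also bounded by one, so the replacement costs $o(1)$ after averaging.

Put $\tilde H=tHq(S)$. Given $X$, we have reached the model
$$\binom AY=\binom{\tilde Hg+\xi'}{Hb+\omega\tau\xi'+\xi}+\binom{\Xi}{c_0HU^0},\qquad \Xi\sim N\Big(0,\,L^2\sum_jHG_jH^\top\Big).\tag{13}$$
The second summand is conditionally independent of the first, and its law does not depend on $\omega$. It suffices to compare the laws of the first summand.

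**Step 3: cancel the correlation.** By Lemma 4,
$$\tilde HH^\top=t(I-F_X),$$
where $F_X$ is symmetric and $\|F_X\|\le Cs^{-\theta/2}$.

Take independent $\nu\sim N(0,(1+\omega\rho)I_d)$ and $\nu'\sim N(0,(1-\omega\rho)I_d)$. The vectors $c_0\tilde H(\nu-\nu')$ and $c_0H(\nu+\nu')$ have covariances $2c_0^2\tilde H\tilde H^\top$ and $2c_0^2HH^\top$. Their cross-covariance is
$$2c_0^2\omega\rho\,\tilde HH^\top=\omega\tau(I-F_X).$$
Subtracting their joint covariance from that of $(\xi',\omega\tau\xi'+\xi)$ leaves
$$C_\omega=\begin{pmatrix}I-2c_0^2\tilde H\tilde H^\top&\omega\tau F_X\\ \omega\tau F_X&(1+\tau^2)I-2c_0^2HH^\top\end{pmatrix}\succeq I/2.$$
So the first summand of (13) has the same law as
$$c_0\binom{\tilde H[(U+\nu)-(U'+\nu')]}{H[(U+\nu)+(U'+\nu')]}+N(0,C_\omega),$$
where the last term is independent of the rest.

The vectors $U+\nu$ and $U'+\nu'$ are independent. By Lemma 3 and (7), each is within total variation $1/400$ of $(\mu_0*N(0,1))^{\otimes d}$, which does not depend on $\omega$. Replacing both vectors, for both signs, costs at most $4/400$.

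Only $C_\omega$ still depends on the sign. By the choice of $t$,
$$\|C_1-C_{-1}\|_F\le C\tau\sqrt n\,s^{-\theta/2}\le C\ell^{-8}.$$
Applying (4) and adding the costs of the three steps proves (12).

### 3.4 Conclusion

Suppose an estimator had error less than $\tau$ with probability at least $0.95$ throughout $\Theta$. By Section 3.2, its sign would test $P_1$ against $P_{-1}$ with total error at most $0.1+o(1)$. This contradicts (12). Hence
$$\mathcal R\ge\tau\ge c\min\Big\{\frac s{nk},\ \frac{s^{\theta/2}}{\sqrt n\,\ell^9}\Big\}.$$
Since $k\asymp\log(2+s^2/n)$, this proves (2) for $s\le n/\ell^2$.

For $n/\ell^2<s\le p$, use monotonicity and the bound at $s_0=\lfloor n/\ell^2\rfloor$. There the second term is the smaller one, because $\theta<1$. Also $s_0^{\theta/2}\ge c\,s^{\theta/2}/\ell$. This completes the proof of (2). ∎

## 4. Proof of the upper bound

In view of (1), it suffices to attain error $C\ell^2s^{\theta/2}/\sqrt n$. Split the sample into parts of sizes $n_1,n_1,n_2$, where $n_1=\lfloor n/\ell\rfloor$ and $n_2=n-2n_1$. Notation introduced in this section is local to it.

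### 4.1 Pilot and residual score

If $s\log p\le cn_1$, let $\tilde\beta$ be the Lasso on the first part, with penalty $C\sqrt{\log p/n_1}$. Its Euclidean error is at most $C\sqrt{s\log p/n_1}$ with high probability [16, 17]. Otherwise set $\tilde\beta=0$. In both cases, $\Delta=\beta-\tilde\beta$ satisfies, with high probability,
$$\|\Delta\|\le C\min\{1,\ \ell\sqrt{s/n}\}.\tag{14}$$

Condition on the first part and assume (14). Let $\hat c$ be the average of $W_i(Y_i-W_i^\top\tilde\beta)$ over the second part. It has mean $\Gamma\Delta$ and covariance at most $CI/n_1$.

### 4.2 The filter

This is the filter of Lu [8]. Let $\phi$ map $D\setminus J$ conformally onto an annulus $\{\varrho<|w|<1\}$, with $J$ corresponding to the inner circle and $\phi(1)>0$. Then $\phi$ commutes with complex conjugation, and $|\phi|=\varrho^h$. In particular, $\phi(1)=\varrho^\theta$.

The boundary values of $\phi$ on the two sides of $J$ are conjugate and have modulus $\varrho$. So, for each integer $M\ge1$, the function $\phi^M+(\varrho^2/\phi)^M$ extends continuously, and hence analytically, across $J$. It is bounded by $2$ on $D$ and by $2\varrho^M$ on $J$. Its value at $1$ is at least $\varrho^{M\theta}$.

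Choose $M$ with $\varrho^M\asymp s^{-1/2}$ and normalize. This gives an analytic function $f$ on $D$, real on the real axis, with
$$f(1)=1,\qquad \sup_J|f|\le Cs^{-(1-\theta)/2},\qquad \sup_D|f|\le Cs^{\theta/2}.$$
Write $(1-f(\zeta))/(1-\zeta)=\sum_k\psi_k\zeta^k$. Cauchy's estimate gives
$$|\psi_k|\le Cs^{\theta/2}\gamma^{-k/2}.\tag{15}$$
Choose $k_*=O(\ell)$ so that truncating the series at $k_*$ changes it by at most $1/n$ on $J$.

The matrix $B=I-\Gamma$ has spectrum in $J$. Therefore $\bar u=\sum_{k\le k_*}\psi_kB^ke_1$ satisfies
$$\|\Gamma\bar u-e_1\|\le Cs^{-(1-\theta)/2},\qquad\|\bar u\|\le C.\tag{16}$$

### 4.3 Estimating the powers

We use U-statistics, in the spirit of [18, 19]. Let $\hat B_k$ be the average of
$$(I-W_{i_1}W_{i_1}^\top)\cdots(I-W_{i_k}W_{i_k}^\top)$$
over ordered tuples of distinct indices from the third part, with $\hat B_0=I$. Then $\mathbb E\hat B_k=B^k$.

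**Lemma 6.** For unit vectors $a,b$ and $k\le k_*$, we have $\operatorname{Var}(a^\top\hat B_kb)\le Ck\gamma^k/n$.

*Proof.* Write $I-W_iW_i^\top=B-\Gamma^{1/2}M_i\Gamma^{1/2}$, where $M_i=Z_iZ_i^\top-I$ and $Z_i\sim N(0,I_p)$. Expand the product and group the terms by their number $j$ of random factors. Different groups are orthogonal in $L^2$.

Up to sign, group $j$ is the coefficient of $z^{k-j}$ in
$$T_j(z)=\frac1{(n_2)_j}\sum_{i_1,\dots,i_j\text{ distinct}}a_z^\top M_{i_1}D_zM_{i_2}\cdots D_zM_{i_j}b_z.$$
Here $(n_2)_j$ is the falling factorial, $D_z=\Gamma(I-zB)^{-1}$ and $a_z=\Gamma^{1/2}(I-zB)^{-1}a$, with $b_z$ defined similarly. For $|z|=1$, we have $\|D_z\|\le1$ and $\|a_z\|,\|b_z\|\le\sqrt\kappa$. By Cauchy's formula, it suffices to bound $\mathbb E|T_j(z)|^2$ on that circle.

Only pairs of tuples with the same index set contribute. The identity
$$\mathbb E\,(M_i)_{uv}(M_i)_{u'v'}=\delta_{uu'}\delta_{vv'}+\delta_{uv'}\delta_{vu'}$$
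expresses $(n_2)_j\,\mathbb E|T_j(z)|^2$ as a sum of $2^jj!$ contractions of two matrix chains. Each contraction has two open paths, which together contribute at most $\kappa^2$ in modulus. Each closed loop contributes the trace of a product of matrices of norm at most one, so at most $p$.

Close each chain with an extra edge joining its ends. The two chains now define perfect matchings $P_0$ and $P$ of the $2j$ matrix-index slots, with $P_0$ fixed. A contraction is determined by $P$ and the starting slot of the second chain. Its number of closed loops is at most $\mathrm{cyc}(P_0\cup P)-1$, since some cycle uses an extra edge. By Wick's formula,
$$\sum_Pp^{\mathrm{cyc}(P_0\cup P)}=\mathbb E\|Z_1\|^{2j}=p(p+2)\cdots(p+2j-2).$$
Consequently,
$$\mathbb E|T_j(z)|^2\le\frac{2j\kappa^2(p+2j)^{j-1}}{(n_2)_j}\le\frac{Cj\gamma^j}n.$$
The last step uses $j=O(\ell)$ and $(p+2j)/(n_2-j)=\gamma(1+O(1/\ell))$. Summing over $1\le j\le k$ proves the lemma. ∎

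### 4.4 The estimator

Set
$$\hat u=\sum_{k\le k_*}\psi_k\hat B_ke_1,\qquad \hat\beta_1=\tilde\beta_1+\hat u^\top\hat c.$$
Then $\mathbb E\hat u=\bar u$. By (15), Lemma 6 and Minkowski's inequality,
$$\operatorname{Cov}(\hat u)\preceq C\ell^3s^\theta I/n.$$
Since $p=O(n)$, this also gives $\mathbb E\|\hat u\|^2\le C\ell^3s^\theta$. Decompose the error as
$$\hat\beta_1-\beta_1=\hat u^\top(\hat c-\Gamma\Delta)+(\hat u-\bar u)^\top\Gamma\Delta+(\Gamma\bar u-e_1)^\top\Delta.$$
By independence of the three parts, together with (14) and (16), the conditional second moments of the three terms are at most
$$C\ell^4s^\theta/n,\qquad C\ell^3s^\theta/n,\qquad C\ell^2s^\theta/n.$$
Markov's inequality proves (3). ∎

## 5. Proof of Corollary 2 and remaining gaps

For (a), choose $\gamma>1$ with $\lceil\gamma n\rceil\le p$ for all large $n$. Apply monotonicity and (2) at sparsity $\min(s,n)$. After multiplication by $\sqrt n$, both terms in the minimum diverge.

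For (b), choose $\gamma_0$ so large that $(1-\eta)(2-\theta(\gamma_0,\kappa))<1$. For large $n$ and $s\le n^{1-\eta}$, the first term in the minimum in (2) is then the smaller one. Monotonicity in $p$ gives the lower bound, and (1) gives the upper bound. ∎

We do not determine the exact logarithmic factors, and we do not treat the critical window $p/n\to1$. Below that window, for $p\le(1-c)n$, least squares attains $n^{-1/2}$ at every sparsity.
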